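# $L^2$ holomorphic two-forms and Kollár's conjecture for threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Galois covering of a compact Kähler manifold of dimension at least three. We prove that if no compact curve or higher-dimensional compact subvariety passes through a general point of the covering, then it carries no nonzero $L^2$ holomorphic two-form. As an application, we settle in dimension three Kollár's conjecture that $\chi(X,K_X)\ge 0$ when $X$ has generically large fundamental group. We assume neither linearity nor residual finiteness of the group, and no curvature condition. The proof pairs $L^2$ harmonic forms with the curvature of varying metrics on an ample line bundle.

## 1. Introduction

The generic vanishing theorem of Green and Lazarsfeld [GL87] implies that $\chi(X,K_X)\geq 0$ when $X$ has maximal Albanese dimension. Kollár proposed that only the size of the fundamental group matters for this inequality.

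**Definition 1.1.** Let $X$ be a compact Kähler manifold and let $\widetilde X\to X$ be a connected unramified Galois covering with group $\Gamma$. We call $\widetilde X$ *generically large* if the union of its positive-dimensional irreducible compact analytic subsets has measure zero. We say that $X$ has *generically large fundamental group* if its universal covering is generically large.

**Conjecture 1.2** (Kollár [Ko95, 18.12.1]). *If a smooth projective variety $X$ has generically large fundamental group, then $\chi(X,K_X)\ge 0$.*

Put $n=\dim X$, and let $\mathcal H^p=\mathcal H^p(\widetilde X)$ be the space of $L^2$ holomorphic $p$-forms on $\widetilde X$. Atiyah's index theorem [At76] gives
$$
\chi(X,K_X)=\sum_{p=0}^n(-1)^{n-p}\dim_\Gamma\mathcal H^p . \tag{1.1}
$$
The conjecture would therefore follow from the vanishing of $\mathcal H^p$ for $p<n$.

This vanishing is known under additional hypotheses. Gromov [Gr91] proved it when the Kähler form has a bounded primitive on $\widetilde X$. Jost–Zuo [JZ00] and Cao–Xavier [CX01] allowed primitives of linear growth. Deng and Wang [DW24] proved the conjecture when $\pi_1(X)$ has a generically large linear representation.

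For arbitrary groups, the known case is $p=1$, where $L^2$ one-forms come from curves [Gr89, ABR92]. This covers surfaces. For threefolds of general type, Miyaoka's inequality [Mi87] gives the conjecture when there is a Gorenstein minimal model. To our knowledge, the case $p=2$ and the conjecture for arbitrary threefolds have remained open.

Our argument is related to the analytic approach to injectivity theorems of Enoki [En93] and Fujino–Matsumura [FM21]. There a class is represented by an $L^2$ harmonic form $u$ on a complete Kähler manifold. The Bochner–Kodaira–Nakano identity then controls the curvature term $\langle\sqrt{-1}\Theta\,\Lambda u,u\rangle$ uniformly over a family of metrics. In [FM21] this control shows that $su$ is asymptotically harmonic for a given section $s$. Here the same term is read in the opposite direction: we fix $u$ and obtain a bound for the curvature of *every* bounded semipositive metric on an ample line bundle. The bound holds in the directions singled out by $u$, and it forces compact subvarieties to exist.

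### 1.1. Main results

**Theorem A** (Vanishing of two-forms). *Let $\widetilde X$ be a generically large Galois covering of a compact Kähler manifold of dimension $n$. Then $\mathcal H^p=0$ for every $p\le 2$ with $p<n$.*

**Theorem B** (Kollár's conjecture for threefolds). *Let $X$ be a compact Kähler threefold with generically large fundamental group. Then*
$$\chi(X,K_X)=\dim_{\pi_1(X)}\mathcal H^3\ \geq\ 0 .$$
*If the inequality is strict, then $X$ is of general type.*

The first corollary is the analogue for two-forms of Gromov's theorem on one-forms.

**Corollary C.** *Suppose that a Galois covering of a smooth projective variety carries a nonzero $L^2$ holomorphic two-form. Then a general point of the covering lies on a compact analytic subset of codimension at most two.*

**Corollary D.** *In Theorem A, let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of $\Gamma$ of finite index $d_i$ with trivial intersection, and put $X_i=\widetilde X/\Gamma_i$. If $n\ge3$, then $h^{2,0}(X_i)/d_i\to0$. If $n=3$, then $p_g(X_i)/d_i\to\chi(X,K_X)$.*

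These statements follow from a result valid in every dimension. Under the isomorphism $\Omega^{n-1}\simeq T\otimes K$, the elements of $\mathcal H^{n-1}$ generate a subsheaf $\mathcal D\otimes K$ on $\widetilde X$. Let $\mathcal F$ be the smallest saturated subsheaf of the tangent sheaf that contains $\mathcal D$ and is closed under brackets. It is $\Gamma$-stable, so it is a foliation on $X$.

**Theorem 1.3.** *Let $X$ be projective of dimension $n\geq 2$, let $\widetilde X$ be generically large, and assume that $\mathcal H^{n-1}\neq0$. Then $\mathcal F$ has rank at least two and codimension at least two.*

We do not prove Conjecture 1.2 in dimension four or more. By Theorems A and 1.3, a positive answer to the following problem would give it for fourfolds.

**Problem 1.4.** In Theorem 1.3, can one exclude the case where $n=4$ and $\mathcal F$ has rank two?

The results also hold with coefficients.

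**Theorem 1.5** (Twists). *In Theorem A, let $E$ be a Nakano semipositive vector bundle on $X$. Then $\widetilde X$ carries no nonzero $L^2$ harmonic $E$-valued $(n,q)$-form for $q\geq\max\{1,n-2\}$. In particular, $\chi(X,K_X\otimes E)\ge0$ if $n\le3$.*

Section 2 collects preliminary lemmas, and Section 3 proves the leafwise curvature estimate. Section 4 reduces the main results to Theorem 1.3, which is proved in Section 5. Section 6 treats Theorem 1.5.

## 2. Preliminaries

Objects on $X$ and their pull-backs to $\widetilde X$ are denoted by the same letter. From now on $\widetilde X$ is generically large and $n\geq1$, so $\Gamma$ is infinite. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

Let $s$ be a holomorphic section on $\widetilde X$ of a bundle pulled back from $X$. The Cauchy estimates give
$$
|\nabla^js|^2(x)\le C\int_{B(x,1)}|s|^2\,dV\qquad(j\le2). \tag{2.1}
$$
Hence $L^2$ holomorphic sections tend to zero at infinity. Their restrictions to the preimage of a submanifold of $X$ are again $L^2$.

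Partial sums of a $\Gamma$-equivariant partition of unity give compactly supported functions $\chi_j\nearrow1$. Their first and second derivatives are uniformly bounded, and they equal $1$ on any given compact set for large $j$.

Since $\widetilde X$ is complete Kähler, every $\sigma\in\mathcal H^p$ is closed, and $\sigma\mapsto\omega^{n-p}\wedge\sigma$ identifies $\mathcal H^p$ with the space of $L^2$ harmonic $(n,n-p)$-forms. In particular, $\mathcal H^0=0$.

The following argument goes back to Gromov [Gr91]; see also [Ca95, Ko95].

**Lemma 2.1.** *Let $V$ be a vector bundle on $X$. Let $\mathcal S\ne0$ be a closed $\Gamma$-stable space of $L^2$ holomorphic sections of $V$ on $\widetilde X$ whose elements are pairwise proportional. Then the differentials of their ratios span the cotangent space at a general point. Moreover, the saturated rank one subsheaf $L\subset V$ containing $\mathcal S$ is big, and $X$ is projective.*

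*Proof.* The line bundle $L$ and the base ideal of $\mathcal S$ descend to $X$. Take a principalization $X'\to X$ of this ideal, and let $\widetilde X'$ be the induced covering. Then $\mathcal S$ is a base point free space of sections of a line bundle $L'$ on $\widetilde X'$. By the closed graph theorem, it embeds continuously in the Fréchet space of all sections.

Let $\Phi:\widetilde X'\to\mathbb P(\mathcal S^*)$ be the associated map. The pull-back $h$ of the Fubini–Study metric is a smooth $\Gamma$-invariant metric on $L'$.

For $s\in\mathcal S$, the translates $\gamma^*s$ tend weakly to zero as $\gamma\to\infty$, so $|s|_h\to0$ at infinity. Given $x$, let $s$ be a unit vector orthogonal to the sections vanishing at $x$. Then $|s|_h=1$ on the fibre of $\Phi$ through $x$. Thus the fibres of $\Phi$ are compact, and generic largeness forces $\Phi$ to have generic rank $n$.

The curvature of $h$ is therefore semipositive, and positive somewhere. By [Si84], $L'$ is big, and hence so is $L$. A Kähler Moishezon manifold is projective. $\square$

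More generally, **$X$ is projective as soon as some $\mathcal H^p$ is nonzero.** Indeed, let $m$ be the generic rank of the subsheaf generated by $\mathcal H^p$. Apply Lemma 2.1 to the closed span of the $m$-fold exterior products in $\bigwedge^m\Omega^p$. These products are $L^2$ by (2.1).

As in [FM21, Section 3], Fubini's theorem allows induction on the dimension.

**Lemma 2.2** (Restriction). *Assume that $X$ is projective and that $\mathcal H^p\neq0$ for some $1\le p<n$. Then there is a smooth complete intersection $Y\subset X$ of dimension $p+1$ whose preimage $\widetilde Y$ is connected, is generically large, and satisfies $\mathcal H^p(\widetilde Y)\ne0$.*

*Proof.* Suppose that $n>p+1$, and fix $0\neq\sigma\in\mathcal H^p$. The smooth hyperplane sections $H$ with $\sigma|_{\widetilde H}\neq0$ contain a nonempty open set of hyperplanes. The restriction is $L^2$ by (2.1), and $\widetilde H$ is connected by the Lefschetz theorem.

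Apply Fubini's theorem to the incidence variety. For almost every $H$, the null set of Definition 1.1 meets $\widetilde H$ in a null set, so $\widetilde H$ is generically large. Now iterate. $\square$

When $X$ is projective, we fix a polarization as follows. Take an ample line bundle $A$ such that the Hilbert space $\mathcal K$ of its $L^2$ holomorphic sections on $\widetilde X$ generates one-jets at every point. Such an $A$ exists by the $L^2$ estimates for $\bar\partial$ on complete Kähler manifolds [De, Chapter VIII].

Let $h$ be the metric on $A$ for which $\sum|e_j|_h^2=1$, where $(e_j)$ is an orthonormal basis of $\mathcal K$. This metric is $\Gamma$-invariant, and we take its Chern form as the Kähler form $\omega$. Since each $e_j$ tends to zero at infinity, $\dim\mathcal K=\infty$. We write $\omega_\varphi=\omega+dd^c\varphi$, and call $\varphi$ *$\omega$-psh* if it is quasi-plurisubharmonic and $\omega_\varphi\ge0$.

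Let $\mathcal K'\subset\mathcal K$ be a closed subspace of finite codimension $N$, and let $e_1,\dots,e_N$ be an orthonormal basis of its orthogonal complement. Put
$$
R=\sum_{j\le N}|e_j|_h^2,\qquad \varphi_{\mathcal K'}=\log(1-R). \tag{2.2}
$$
Then $\varphi_{\mathcal K'}\le0$ is $\omega$-psh. Its polar set $\{R=1\}$ is the base locus of $\mathcal K'$. This set is compact because $R\to0$ at infinity.

**Lemma 2.3.** *For $t>0$, the function $v=\max\{\varphi_{\mathcal K'},-t\}$ belongs to $W^{1,2}(\widetilde X)$, and*
$$\int|dv|^2\,dV\le CtN,$$
*where $C$ is independent of $\mathcal K'$ and $t$.*

*Proof.* Put $\widehat R(x)=\int_{B(x,1)}R\,dV$. Then $\int\widehat R\,dV\le CN$. By (2.1), $R$ and its first two derivatives are bounded by $C\widehat R$.

Where $\widehat R$ is smaller than a fixed constant, this gives $\Delta\varphi_{\mathcal K'}\ge-C\widehat R$. Elsewhere the same inequality follows from $\omega$-plurisubharmonicity. Hence $\Delta v\geq-C\widehat R$. Since $0\le v+t\le t$, we obtain
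$$
\Delta(v^2+2tv)\ \ge\ 2|dv|^2-Ct\widehat R .
$$
The function $v$ is bounded, and it is integrable because $|v|\le C_tR$. Test the inequality against $\chi_j$ and let $j\to\infty$. The left side tends to zero, which proves the estimate. $\square$

Finally, recall that $\widetilde X$ is *nonparabolic* if, for every compact set $K$,
$$\int_K u^2\,dV\le C_K\int|du|^2\,dV\qquad(u\in C_c^\infty(\widetilde X)).$$
In this case the completion $D_0$ of $C_c^\infty(\widetilde X,\mathbb R)$ for the norm $\|du\|$ is a Hilbert space of functions in $W^{1,2}_{\rm loc}$. It contains $W^{1,2}(\widetilde X)$ and contains no nonzero constant. It is stable under composition with Lipschitz functions, of one or several variables, that vanish at the origin.

By Varopoulos' theorem [VSC92, Chapters VI and X], $\widetilde X$ is nonparabolic unless $\Gamma$ contains $\mathbb Z$ or $\mathbb Z^2$ with finite index.

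## 3. Leafwise curvature estimate

In this section $X$ is projective, $n\geq2$, and $\mathcal H^{n-1}\neq0$. For $\sigma\in\mathcal H^{n-1}$, put
$$T_\sigma=(\sqrt{-1})^{(n-1)^2}\sigma\wedge\bar\sigma .$$
This is a closed positive $(n-1,n-1)$-form of finite mass. Up to a positive constant, $T_\sigma\wedge\theta$ is the Bochner–Kodaira curvature term $\langle\theta\wedge\Lambda u,u\rangle\,dV$ of the harmonic form $u=\omega\wedge\sigma$.

**Lemma 3.1.** *Let $T$ be a closed positive $(n-1,n-1)$-current of finite mass on $\widetilde X$, and let $\varphi$ be a bounded $\omega$-psh function. Assume that $T$ or $\varphi$ is smooth. Then*
$$\int T\wedge\omega_\varphi=\int T\wedge\omega .$$

*Proof.* We have $\int\chi_jT\wedge dd^c\varphi=\int\varphi\,T\wedge dd^c\chi_j$. This tends to zero by dominated convergence. The assertion follows by monotone convergence. $\square$

We call a real function $f\in W^{1,2}_{\rm loc}(\widetilde X)$ *basic* if $\partial f\wedge\sigma=0$ almost everywhere for every $\sigma\in\mathcal H^{n-1}$. In that case $df\wedge T_\sigma=0$, so $fT_\sigma$ is closed.

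**Lemma 3.2.** *Every bounded plurisubharmonic function $u$ on $\widetilde X$ is basic.*

*Proof.* We may assume that $u\ge0$. Lemma 3.1 applied to $\varphi=u^2$ gives $T_\sigma\wedge dd^cu^2=0$. Now use $dd^cu^2\geq2\,du\wedge d^cu$. $\square$

Let $k$ be the codimension of $\mathcal F$. Outside a proper analytic subset, every point is the centre of an *adapted chart*. By this we mean a polydisc $U$ of radius $3$, with coordinates $(y,z)\in\mathbb C^{n-k}\times\mathbb C^k$, such that the following hold near $\overline U$:

- the fields $\partial/\partial y_i$ span $\mathcal F$;
- there are $\sigma_1,\dots,\sigma_r\in\mathcal H^{n-1}$, written as $\sigma_j=\iota_{v_j}(dy\wedge dz)$, such that finitely many iterated brackets of the $v_j$ span $\mathcal F$ at every point.

We put $T=\sum_jT_{\sigma_j}$. Let $U'$ be the concentric polydisc of radius $2$, and let $P_z\subset U'$ be the plaque with transverse coordinate $z$. We write $d\lambda$ for Lebesgue measure and $\operatorname{tr}_yS=\sum_iS_{y_i\bar y_i}$.

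A basic function is annihilated by the $v_j$ and the $\bar v_j$, hence by their brackets. On $U$ it therefore depends only on $z$.

**Proposition 3.3.** *For each adapted chart there is a constant $C$ such that*
$$
\int_{U'}f\,\operatorname{tr}_y\omega_\varphi\,d\lambda\ \le\ C\int_{\widetilde X}f\,T\wedge\omega \tag{3.1}
$$
*for every bounded basic function $f\geq0$ and every smooth bounded $\omega$-psh function $\varphi$.*

*Proof.* Let $\psi$ be a potential of $\omega_\varphi$ on $U$. For holomorphic vector fields $v,w$, put $S(v,w)=v\bar w\psi$ and $S(v)=S(v,v)$. This is a semipositive Hermitian form, so $2|S(v,w)|\le S(v)+S(w)$.

Holomorphic vector fields commute with antiholomorphic ones. Hence
$$
S([v,w])=v\bar v\,S(w)+w\bar w\,S(v)-v\bar w\,S(w,v)-w\bar v\,S(v,w).
$$
Suppose that $v$ and $w$ are tangent to $\mathcal F$. Multiply this identity by a cutoff function of $y$, and integrate by parts twice on each plaque. The integral of $S([v,w])$ over a smaller plaque is then bounded by a constant times the integral of $S(v)+S(w)$ over a larger one. The constant is independent of $z$ and $\varphi$.

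Iterate this bound, multiply by $f(z)$, and integrate in $z$. We obtain
$$
\int_{U'}f\operatorname{tr}_y\omega_\varphi\,d\lambda\le C\int_Uf\sum_jS(v_j)\,d\lambda\le C'\int_{\widetilde X} fT\wedge\omega_\varphi .
$$
The current $fT$ is closed, positive and of finite mass, so Lemma 3.1 completes the proof. $\square$

The next criterion is in the spirit of the algebraicity criteria for leaves in [Bo01].

**Lemma 3.4.** *Suppose that $\int_{P_z}\operatorname{tr}_y\omega_\varphi\,d\lambda(y)$ is bounded independently of the smooth bounded $\omega$-psh function $\varphi$. Then $P_z$ is contained in a compact analytic subset of $\widetilde X$.*

*Proof.* Take $s\in\mathcal K$ with $s|_{P_z}\not\equiv0$. Apply the hypothesis to $\varphi=\log(|s|_h^2+\eta)$ and let $\eta\to0$. This bounds the volume of the divisor of $s|_{P_z}$. By Lelong's inequality, the vanishing order of $s|_{P_z}$ at the centre is bounded independently of $s$.

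It follows that the sections vanishing on $P_z$ form a closed subspace of finite codimension in $\mathcal K$. Its base locus contains $P_z$, and it is compact by the remark following (2.2). $\square$

## 4. Reduction to Theorem 1.3

*Proof of Theorem A.* We know that $\mathcal H^0=0$. Suppose that $\mathcal H^p\ne0$ for some $p\in\{1,2\}$ with $p<n$. Then $X$ is projective, and by Lemma 2.2 we may assume that $n=p+1\le3$. But Theorem 1.3 implies $n\geq4$, a contradiction. $\square$

*Proof of Theorem B.* The equality follows from (1.1) and Theorem A. If $\mathcal H^3\neq0$, then $K_X$ is big by Lemma 2.1. $\square$

*Proof of Corollary C.* We use the $\Gamma$-reduction $X\dashrightarrow Y$ of Campana and Kollár [Ca94, Ko95]. Its general fibres lift to compact subvarieties of the covering. Every irreducible compact analytic subset through a very general point of the covering projects into a fibre.

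Suppose that $\dim Y\geq3$. A very general complete intersection threefold $W\subset X$ is generically finite over its image in $Y$, so the induced covering of $W$ is generically large. As in Lemma 2.2, we can choose $W$ so that the two-form restricts to a nonzero $L^2$ form. This contradicts Theorem A. $\square$

*Proof of Corollary D.* Let $p\le2$ and $p<n$, and suppose that $h^{p,0}(X_i)\geq cd_i$ for infinitely many $i$. The Bergman density of $H^0(X_i,\Omega^p)$ is invariant under $\Gamma/\Gamma_i$, and its average is bounded below.

Hence there are forms $\sigma_i$ of norm one on $X_i$, and points $x_i$ in a fixed compact subset of $\widetilde X$, such that $|\sigma_i(x_i)|\geq c'>0$. Every compact subset of $\widetilde X$ embeds in $X_i$ for large $i$. Montel's theorem and Fatou's lemma now produce a nonzero element of $\mathcal H^p$, contrary to Theorem A.

Thus $h^{p,0}(X_i)=o(d_i)$. For $n=3$, combine this with $\chi(X_i,K_{X_i})=d_i\chi(X,K_X)$. $\square$

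## 5. Proof of Theorem 1.3

The proof has six steps. Step 1 treats the two extreme ranks. The remaining steps exclude codimension one, where the difficulty is that the leaves might be dense in real hypersurfaces.

### Step 1. The foliation has neither rank one nor codimension zero

Suppose that $\mathcal F$ has rank one. Then any two nonzero elements of $\mathcal H^{n-1}$ satisfy $\sigma'=f\sigma$ for a meromorphic function $f$. Both forms are closed, so $df\wedge\sigma=0$. All these ratios are therefore constant along $\mathcal F$, which contradicts Lemma 2.1.

Suppose that $k=0$. Proposition 3.3 with $f=1$ and Lemma 3.4 show that an open subset of $\widetilde X$ lies in a compact analytic subset. This is impossible, since $\widetilde X$ is connected and noncompact.

### Step 2. Closed $L^2$ one-forms

Step 1 proves the theorem for $n=2$. By Lemma 2.2, it follows that $\mathcal H^1=0$ in every dimension $n\ge2$. An $L^2$ harmonic one-form on a complete Kähler manifold is the sum of an element of $\mathcal H^1$ and the conjugate of one. The $L^2$ Hodge decomposition therefore gives
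$$
\{\text{closed real }L^2\text{ one-forms}\}=\overline{d\,C_c^\infty(\widetilde X,\mathbb R)} . \tag{5.1}
$$

From now on we assume that $k=1$, and we derive a contradiction.

### Step 3. The covering is nonparabolic

Otherwise, after replacing $X$ by a finite covering, we may assume that $\Gamma=\mathbb Z^m$. Unitary characters $\rho\in\widehat\Gamma$ define flat line bundles $L_\rho\in\operatorname{Pic}^0(X)$.

Take $0\neq\sigma\in\mathcal H^{n-1}$. By Plancherel's theorem, the Fourier series $\sum_\gamma\rho(\gamma)^{-1}\gamma^*\sigma$ defines, for almost every $\rho$, a closed holomorphic form $\sigma_\rho$ on $X$ with values in $L_\rho$. This form is nonzero for a set of $\rho$ of positive measure.

The form $\omega\wedge\sigma_\rho$ is harmonic. Hence $L_\rho$ belongs to the closed algebraic subset
$$
\Sigma=\{L\in\operatorname{Pic}^0(X)\mid H^1(X,K_X\otimes L)\neq0\}
$$
for a set of $\rho$ of positive measure. By real analyticity, $\Sigma$ contains the image of $\widehat\Gamma$. It therefore contains the Zariski closure $B^\vee$ of this image, which is an abelian subvariety.

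Let $a:X\to B$ be the morphism to the dual abelian variety. Every $\rho\in\widehat\Gamma$ is pulled back from $\pi_1(B)$. The components of a general fibre of $a$ therefore lift to compact submanifolds of $\widetilde X$, and so $\dim a(X)=n$.

The generic vanishing theorem ([GL87]; see [FM21, Theorem F] for this form) says that
$$\operatorname{codim}\{L\in\operatorname{Pic}^0(B)\mid H^q(X,K_X\otimes a^*L)\ne0\}\ \geq\ q-(n-\dim a(X)).$$
For $q=1$, this contradicts $B^\vee\subset\Sigma$.

We may thus use the space $D_0$. Let $\mathcal V\subset D_0$ be the subspace of basic functions. It is closed and $\Gamma$-stable.

### Step 4. Construction of basic functions

**Proposition 5.1.** *For every relatively compact open set $\Omega\subset\widetilde X$, some element of $\mathcal V$ is equal to a nonzero constant on $\Omega$.*

*Proof.* Fix an adapted chart; here $z\in\mathbb C$. For an integer $\ell\geq1$, put $Q=\ell^2$ and $\delta=1/(2\ell)$. Choose $Q$ disjoint open discs of radius $\delta$ in the unit square, with centres $z_1,\dots,z_Q$.

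Let $m$ be an integer, to be fixed independently of $\ell$. Let $\mathcal K_\ell\subset\mathcal K$ consist of the sections vanishing to order at least $m$ at all the points $(0,z_i)$. Its codimension is at most $m^nQ$. Put $\varphi_\ell=\varphi_{\mathcal K_\ell}$ and $S=\omega_{\varphi_\ell}$.

Apply (3.1) with $f=1$ to $\log(e^{\varphi_\ell}+\eta)$, and let $\eta\to0$. We obtain
$$
\int_{U'}\operatorname{tr}_yS\,d\lambda\le C_0, \tag{5.2}
$$
where $C_0$ is independent of $\ell$ and $m$.

The ellipsoids $E_i=\{|y|^2+\delta^{-2}|z-z_i|^2<1\}$ are disjoint and lie in a fixed compact set $K\subset U'$. The current $S$ has Lelong number at least $m$ at the centre of each. Lelong's inequality in the coordinates $(y,(z-z_i)/\delta)$ reads
$$
\int_{E_i}\bigl(S_{z\bar z}+\delta^{-2}\operatorname{tr}_yS\bigr)\,d\lambda\ \geq\ c_nm ,
$$
where $c_n>0$ depends only on $n$. Sum over $i$, and use (5.2) together with $\delta^{-2}=4Q$. If we fix $m$ with $c_nm\geq4C_0+1$, then
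$$
\int_KS_{z\bar z}\,d\lambda\geq Q . \tag{5.3}
$$

The functions $g_\ell=\varphi_\ell/Q$ are nonpositive, and $dd^cg_\ell\geq-\omega/Q$. For every $c>0$, Lemma 2.3 with $t=cQ$ gives
$$
\max\{g_\ell,-c\}\in D_0,\qquad \|d\max\{g_\ell,-c\}\|^2\le Cm^nc . \tag{5.4}
$$
No subsequence of $g_\ell$ tends locally uniformly to $-\infty$. Otherwise (5.4) and weak compactness would put the constant $-c$ in $D_0$.

A subsequence therefore converges in $L^1_{\rm loc}$ to a plurisubharmonic function $g\le0$. By (5.3), $dd^cg\neq0$, so $g<0$ everywhere by the maximum principle.

By (5.4) and Lemma 3.2, $\max\{g,-c\}\in\mathcal V$ for every $c>0$. Since $g$ is upper semicontinuous, this function equals $-c$ on $\Omega$ when $c$ is small. $\square$

### Step 5. Two independent basic functions

The dichotomy between proportional and independent differentials is familiar from [Gr89, ABR92, NR95], where it is applied to pluriharmonic functions. Here the functions are only of Sobolev class, and we argue with capacities.

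**Proposition 5.2.** *There are $u_1,u_2\in\mathcal V$ such that $du_1\wedge du_2\neq0$ on a set of positive measure.*

*Proof.* Suppose that $du\wedge dv=0$ for all $u,v\in\mathcal V$. Then $\chi(v)\,du$ is closed for every smooth function $\chi$ that is bounded and has bounded derivative. Passing to a limit, $\mathbf 1_{\{v<a\}}du$ is closed for every $a\in\mathbb R$. By (5.1), this form is the differential of an element of $D_0$, which is clearly basic. Thus
$$
\mathbf 1_{\{v<a\}}\,du\in d\mathcal V\qquad(u,v\in\mathcal V). \tag{5.5}
$$

Let $\Omega$ be a nonempty connected relatively compact open set. Let $\mathcal V_\Omega\subset\mathcal V$ be the closed subspace of functions that are constant on $\Omega$. Let $u_\Omega\in\mathcal V_\Omega$ represent the functional $v\mapsto v(\Omega)$, that is,
$$\langle du_\Omega,dv\rangle=v(\Omega)\qquad(v\in\mathcal V_\Omega).$$
By Proposition 5.1, the number $a_\Omega=u_\Omega(\Omega)=\|du_\Omega\|^2$ is positive. Testing against truncations of $u_\Omega$ gives
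$$
0\le u_\Omega\le a_\Omega,\qquad\int_{\{u_\Omega<a\}}|du_\Omega|^2\,dV=a\quad(0<a\le a_\Omega). \tag{5.6}
$$

**Claim.** If $\Omega\subset\Omega'$ are two such sets, then $u_{\Omega'}=\min\{u_\Omega,a_{\Omega'}\}$.

Write $u=u_\Omega$, $u'=u_{\Omega'}$ and $a'=a_{\Omega'}$. The function $u'$ is the orthogonal projection of $u$ onto $\mathcal V_{\Omega'}$, so $a'\le a_\Omega$.

Put $G=\{u'<a'\}$. This set is disjoint from $\Omega'$, and $du'=0$ almost everywhere outside $G$. By (5.5), multiplication by $\mathbf 1_G$ maps $d\mathcal V$ into $d\mathcal V_{\Omega'}$. For $v\in\mathcal V_{\Omega'}$ we therefore have
$$
\langle\mathbf 1_Gdu,dv\rangle=\langle du,\mathbf 1_Gdv\rangle=\langle du',\mathbf 1_Gdv\rangle=\langle du',dv\rangle .
$$
Hence $\mathbf 1_Gdu=du'$.

Next put $w=\min\{|u-u'|,1\}$ and $b=w\,(a'-u')$. Then $b\in\mathcal V$, and $b=0$ on $\Omega'$. Since $dw=0$ on $G$, we have $db=-w\,du'$. It follows that
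$$0=\langle du',db\rangle=-\int w\,|du'|^2\,dV .$$
Thus $db=0$, and so $b=0$. This means that $u=u'$ on $G$, and in particular $G\subset\{u<a'\}$.

The integral of $|du|^2$ over $G$ is $\|du'\|^2=a'$. By (5.6), its integral over $\{u<a'\}$ is also $a'$. Therefore
$$d\min\{u,a'\}=\mathbf 1_Gdu=du',$$
which proves the claim.

Now fix $\Omega$. Choose $\Omega'$ containing $\Omega$ and the translates $\gamma\Omega$, where $\gamma$ runs through a finite generating set of $\Gamma$. Since $u_{\gamma\Omega}=u_\Omega\circ\gamma^{-1}$, the claim gives
$$
u_{\Omega'}=\min\{u_{\gamma\Omega},a_{\Omega'}\}=u_{\Omega'}\circ\gamma^{-1}.
$$
So $u_{\Omega'}$ is $\Gamma$-invariant and has finite positive energy. This is impossible because $\Gamma$ is infinite. $\square$

### Step 6. Compact leaves

Take $u=(u_1,u_2)$ as in Proposition 5.2. Choose an adapted chart such that $du_1\wedge du_2\neq0$ on a subset of $U'$ of positive measure. On this chart, $u$ is a $W^{1,2}_{\rm loc}$ map from the $z$-disc to $\mathbb R^2$. Its Jacobian is nonzero on a set $Z\subset\{|z|<2\}$ of positive area.

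Let $\mu$ be the push-forward of the finite measure $T\wedge\omega$ under $u:\widetilde X\to\mathbb R^2$. By Lebesgue's differentiation theorem,
$$
\mu(B(\xi,\varepsilon))=O(\varepsilon^2)\qquad(\varepsilon\to0) \tag{5.7}
$$
for almost every $\xi\in\mathbb R^2$.

A Sobolev map is approximately differentiable almost everywhere. Outside a null set, it is Lipschitz on each of countably many pieces [EG92, Chapter 6]. By the area formula, the preimage in $Z$ of a null set is null. Hence, for almost every $z_0\in Z$, the map $u$ is approximately differentiable at $z_0$ and (5.7) holds at $\xi=u(z_0)$.

Fix such a point $z_0$. Take $0\le\chi\in C_c^\infty(\mathbb R^2)$ equal to $1$ on the unit disc, and put
$$
f_\varepsilon=\varepsilon^{-2}\chi\bigl((u-\xi)/\varepsilon\bigr).
$$
These functions are bounded and basic. By (5.7), $\int f_\varepsilon T\wedge\omega$ stays bounded as $\varepsilon\to0$. By approximate differentiability, there is $c>0$ such that, for small $\varepsilon$, we have $f_\varepsilon=\varepsilon^{-2}$ on a subset of $\{|z-z_0|<\varepsilon\}$ of area at least $c\varepsilon^2$.

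Let $\varphi$ be a smooth bounded $\omega$-psh function. The function
$$I_\varphi(z)=\int_{P_z}\operatorname{tr}_y\omega_\varphi\,d\lambda(y)$$
is continuous and nonnegative. Proposition 3.3 therefore gives
$$
c\,I_\varphi(z_0)\le\liminf_{\varepsilon\to0}\int_{|z|<2} f_\varepsilon I_\varphi\,d\lambda(z)\le C\limsup_{\varepsilon\to0}\int f_\varepsilon T\wedge\omega .
$$
The right side is finite and does not depend on $\varphi$. By Lemma 3.4, the plaque $P_{z_0}$ lies in a compact analytic subset of $\widetilde X$.

These plaques have positive dimension and fill a set of positive measure. This contradicts generic largeness and completes the proof of Theorem 1.3. $\square$

## 6. Twists by Nakano semipositive vector bundles

*Proof of Theorem 1.5.* Let $D$ be the Chern connection of $E$. Let $\mathcal H^p(E)$ be the space of $L^2$ $E$-valued $(p,0)$-forms $\sigma$ on $\widetilde X$ with $D\sigma=0$.

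Let $u$ be an $L^2$ harmonic $E$-valued $(n,q)$-form. Since the metric is complete, the Bochner–Kodaira–Nakano identity gives
$$0=\|D'^*u\|^2+\int\langle\sqrt{-1}\Theta(E)\Lambda u,u\rangle\,dV .$$
Both terms are nonnegative, so $D'^*u=0$. Together with $\bar\partial^*u=0$, this says that $*u\in\mathcal H^{n-q}(E)$.

It thus suffices to show that $\mathcal H^p(E)=0$ for $p\le2$ and $p<n$. The inequality for $\chi$ then follows from Atiyah's theorem.

For $p=0$, the function $|\sigma|$ is constant, hence zero. For $p>0$, the proofs of projectivity and of Lemma 2.2 are unchanged, since the equation $D\sigma=0$ restricts to submanifolds. We may therefore assume that $X$ is projective and that $n=p+1\le3$. The proof of Theorem 1.3 needs three modifications.

**(i) The foliation.** In a local holomorphic frame of $E$, write $\sigma=\sum_\alpha\iota_{v_\alpha}(dy\wedge dz)\otimes e_\alpha$. Let $\mathcal D$ be generated by all the $v_\alpha$, and call a function basic if $\mathcal D$ annihilates it.

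Define $T_\sigma$ using the Hermitian pairing of $E$. It is positive and of finite mass, and it is closed because $D\sigma=0$. For $S\geq0$, the form $T_\sigma\wedge S$ is locally comparable to $\sum_\alpha S(v_\alpha)\,d\lambda$. Hence Section 3, the codimension zero case, and Steps 4–6 apply as written. Statement (5.1) does not involve $E$.

**(ii) Rank one.** If $\mathcal F$ has rank one, then locally $\sigma=dz_1\wedge\dots\wedge dz_{n-1}\otimes e_\sigma$, where $e_\sigma$ is holomorphic and $D_{\partial/\partial y}e_\sigma=0$.

Let $m$ be the generic rank spanned by the $e_\sigma$. Their $m$-fold exterior products are pairwise proportional and parallel in the direction $y$. The ratios of these products are therefore independent of $y$. This contradicts Lemma 2.1, applied to the closed span of the corresponding sections of $\bigwedge^m(\Omega^{n-1}\otimes E)$.

**(iii) Abelian coverings.** In Step 3, the forms $\sigma_\rho$ satisfy $D\sigma_\rho=0$. Hence $\omega\wedge\sigma_\rho$ is a harmonic $(n,1)$-form with values in $E\otimes L_\rho$. The generic vanishing theorem stated there remains valid with $K_X\otimes E$ in place of $K_X$, by [FM21, Theorem F and Theorem 1.12]. This gives the same contradiction.

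So $\mathcal F$ would have rank and codimension at least two, which is impossible for $n\le3$. $\square$

## References

[ABR92] D. Arapura, P. Bressler, M. Ramachandran, *On the fundamental group of a compact Kähler manifold*, Duke Math. J. 68 (1992), 477–488.

[At76] M. F. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976), 43–72.

[Bo01] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001), 161–221.

[Ca94] F. Campana, *Remarques sur le revêtement universel des variétés kählériennes compactes*, Bull. Soc. Math. France 122 (1994), 255–284.

[Ca95] F. Campana, *Fundamental group and positivity of cotangent bundles of compact Kähler manifolds*, J. Algebraic Geom. 4 (1995), 487–502.

[CX01] J. Cao, F. Xavier, *Kähler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature*, Math. Ann. 319 (2001), 483–491.

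[De] J.-P. Demailly, *Complex analytic and differential geometry*, online book.

[DW24] Y. Deng, B. Wang, *$L^2$-vanishing theorem and a conjecture of Kollár*, arXiv:2409.11399.

[EG92] L. C. Evans, R. F. Gariepy, *Measure theory and fine properties of functions*, CRC Press, 1992.

[En93] I. Enoki, *Kawamata–Viehweg vanishing theorem for compact Kähler manifolds*, in Einstein metrics and Yang–Mills connections, Dekker, 1993, 59–68.

[FM21] O. Fujino, S. Matsumura, *Injectivity theorem for pseudo-effective line bundles and its applications*, Trans. Amer. Math. Soc. Ser. B 8 (2021), 849–884.

[GL87] M. Green, R. Lazarsfeld, *Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville*, Invent. Math. 90 (1987), 389–407.

[Gr89] M. Gromov, *Sur le groupe fondamental d'une variété kählérienne*, C. R. Acad. Sci. Paris 308 (1989), 67–70.

[Gr91] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991), 263–292.

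[JZ00] J. Jost, K. Zuo, *Vanishing theorems for $L^2$-cohomology on infinite coverings of compact Kähler manifolds and applications in algebraic geometry*, Comm. Anal. Geom. 8 (2000), 1–30.

[Ko95] J. Kollár, *Shafarevich maps and automorphic forms*, Princeton University Press, 1995.

[Mi87] Y. Miyaoka, *The Chern classes and Kodaira dimension of a minimal variety*, Adv. Stud. Pure Math. 10 (1987), 449–476.

[NR95] T. Napier, M. Ramachandran, *Structure theorems for complete Kähler manifolds and applications to bundles of Lefschetz type*, Geom. Funct. Anal. 5 (1995), 809–851.

[Si84] Y.-T. Siu, *A vanishing theorem for semipositive line bundles over non-Kähler manifolds*, J. Differential Geom. 19 (1984), 431–452.

[VSC92] N. Varopoulos, L. Saloff-Coste, T. Coulhon, *Analysis and geometry on groups*, Cambridge University Press, 1992.
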